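\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newlist{paragraphlist}{enumerate}{1}
\setlist[paragraphlist,1]{leftmargin=*,label={\bfseries\arabic*}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\pt{\partial}
\def\ch{\mathcal{H}}
\def\QED{\hfill Q.E.D.}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Curvature integrals and intrinsic volumes of singular Gromov-Hausdorff limits with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $n$-dimensional Riemannian manifolds with a common lower bound on sectional curvature which converge without collapse to an Alexandrov space $X$. We show that near any point of $X$ of volume density greater than $1/2$ their curvature tensors are dominated by squares of Hessians of uniformly Lipschitz convex functions. It follows that near such a point (1) all exterior powers of the curvature tensor are bounded in $L^1$; and (2) all Lipschitz-Killing curvature measures converge, and the limits depend on $X$ only. This proves Alesker's boundedness and continuity conjectures for intrinsic volumes, in every dimension and degree, when the limit has density greater than $1/2$ everywhere. The singular points of such a limit may be dense. The general case of the conjectures is not settled here.
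\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and general overview of main results.}
\begin{paragraphlist}
\item Weyl \cite{weyl} attached to a closed Riemannian manifold $M^n$ its intrinsic volumes $V_0(M),\dots,V_n(M)$. The number $V_{n-2j}$ is the integral of a polynomial of degree $j$ in the curvature tensor. Alesker \cite{alesker}, in joint work with Petrunin, conjectured the following.

(A) $|V_k(M)|$ is bounded in terms of $n$, the diameter, and a lower bound on the sectional curvature.

(B) If $M_i\to X$ in the Gromov-Hausdorff (GH) sense, with a common lower curvature bound and without collapse, then $V_k(M_i)$ converges to a number depending only on $X$.

A third conjecture expresses the limit in the collapsing case through an integer-valued function on $X$. That function was constructed and classified for surfaces by Alesker, Katz and Prosanov \cite{akp}, and constructed in general by Fujioka \cite{fujioka}.

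\item Both (A) and (B) are known for the volume $V_n$ \cite{bgp}, for the Euler characteristic $V_0$ \cite{gromov}, \cite{kapovitch}, and for the total scalar curvature $V_{n-2}$ \cite{petrunin}, \cite{lp}. The collapsing conjecture was verified for $V_0$ in \cite{fujioka} and for shrinking the fibers of a fixed Riemannian submersion in \cite{alesker-subm}. In higher degrees one meets a problem of sign: by Geroch's example \cite{geroch}, the integrand of degree $j\geq 3$ may be negative where all sectional curvatures are positive.

\item This paper has two goals:
\newline
(1) to bound the \emph{absolute values} of the integrands of all degrees;
\newline
(2) to prove that they converge as measures, also at singular points of $X$.
\newline
We achieve both near every point of $X$ which is not too sharp, in the sense of Definition \ref{D:blunt}.

\item Let us fix the notation. We assume $n\geq 2$. The metric $g$ and the curvature tensor $R$ are treated as double forms, and $[\Theta]$ denotes the top degree coefficient of a double form $\Theta$ (see Subsection \ref{Ss:double}). For $k+2j=n$ the Lipschitz-Killing measure is
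$$\Lambda_k=\frac{[R^jg^k]}{(2\pi)^j\,j!\,k!}\,d\vol,$$
and $\Lambda_k=0$ if $n-k$ is odd. Weyl's formula says that $V_k(M)=\Lambda_k(M)$. Determinants of quadratic forms are taken with respect to $g$.

\begin{definition}\label{D:blunt}
A point $p$ of an $n$-dimensional Alexandrov space is \emph{blunt} if there is no distance non-decreasing map from its space of directions $\Sigma_p$ to a closed hemisphere of the unit sphere $S^{n-1}$.
\end{definition}

Such a map does not decrease the Hausdorff measure. Hence $p$ is blunt whenever its volume density $\ch^{n-1}(\Sigma_p)/\ch^{n-1}(S^{n-1})$ exceeds $1/2$. For example, a cone singularity of codimension two is blunt if its angle exceeds $\pi$.
\end{paragraphlist}

\subsection{The main results.}
\begin{paragraphlist}
\item Let $M_i$ be complete connected $n$-dimensional Riemannian manifolds with $\sec\geq-1$. Let $(M_i,p_i)\to (X,p)$ in the pointed GH-sense, and let $\dim X=n$. Fix Borel GH-approximations $\pi_i\colon M_i\to X$.

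\begin{theorem}\label{T:bound}
Let $p$ be blunt. There exist $\rho,C>0$ such that the following holds on the ball $B(p_i,\rho)$ for all large $i$.
\newline
(1) For any $\eta>0$ there is a smooth function $w$ with $|\nabla w|\leq C$, $\nabla^2w\geq g$, and $\int\det\nabla^2w\leq C$, such that outside a set of volume less than $\eta$ every tangent 2-plane $\sigma$ satisfies
$$|\sec(\sigma)|\leq C\det(\nabla^2w|_\sigma).$$
(2) For every $j\leq n/2$ one has $\int_{B(p_i,\rho)}|R^j|\,d\vol\leq C$.
\end{theorem}

Here $|R^j|$ is the norm of the whole double form $R^j$. Thus part (2) bounds the total variation of every $\Lambda_k$, including the Gauss-Bonnet-Chern measure, and the $L^1$-norms of all Lovelock tensors.

\begin{theorem}\label{T:conv}
Let $p$ be blunt. For every $k$ the measures $(\pi_i)_*\Lambda_k$ converge weakly in a neighborhood of $p$. The limit does not depend on the sequence $M_i$.
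\end{theorem}

\begin{corollary}\label{C:B}
Let $X$ be compact, and let all its points be blunt. Then every $V_k(M_i)$ converges to a number $V_k(X)$ depending only on $X$. If $X$ is a Riemannian manifold, this is its usual intrinsic volume.
\end{corollary}

\item The next corollary is a uniform estimate which allows collapse. Let $v_\kappa(\rho)$ be the volume of a $\rho$-ball in the $n$-dimensional model space of curvature $-\kappa^2$.

\begin{corollary}\label{C:A}
Let $M^n$ be closed, $\sec\geq-\kappa^2$, $\kappa\geq0$, $\kappa\rho\leq 1$, and $\delta>0$. Assume that every $\rho$-ball in the universal cover of $M$ has volume at least $(\frac12+\delta)v_\kappa(\rho)$. Then for all $j$
$$\int_M|R^j|\,d\vol\leq C(n,\delta)\,\rho^{-2j}\vol(M).$$
\end{corollary}

For fixed $\rho,\delta$ this gives (A) for such manifolds, and shows that all intrinsic volumes tend to 0 when the volume does. If the hypothesis holds for $M_i$ with fixed $\delta$ at scales $\rho_i\to0$, and $\vol(M_i)=O(\rho_i^{n-m})$, then $V_k(M_i)\to 0$ for all $k>m$. This is the vanishing predicted in \cite{alesker} for a collapse to dimension $m$.

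\begin{remark}
We do not prove (A) or (B) in general. Our method needs concave functions such that every tangent direction increases one of them. They do not exist near the vertex of a two-dimensional cone of angle at most $\pi$. Such points, as well as general collapsing sequences, are not covered.
\end{remark}

\item There are three main tools. The first is an identity for the minimum points of a family of convex functions. It is linear in the curvature, so no term of uncertain sign appears in it. The second is the Monge-Amp\`ere equation, which turns the resulting integral estimate into the domination of Theorem \ref{T:bound}. The third is a system of differential equations, in auxiliary parameters, for the difference of two limit measures. We show that this system has only the zero solution.
\end{paragraphlist}

\subsection{Organization of the paper.}
In Section \ref{S:prelim} we recall double forms and construct concave coordinates near a blunt point. In Section \ref{S:identity} we prove the identity for minimum points. Theorem \ref{T:bound} is proved in Section \ref{S:domination} and Theorem \ref{T:conv} in Section \ref{S:convergence}. The corollaries are deduced in Section \ref{S:corollaries}.

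\subsection{Relation to earlier work.}
The closest results are Petrunin's bound \cite{petrunin} and the convergence theorem of Lebedeva and Petrunin \cite{lp}; see also Li \cite{li} for manifolds with singularities. These results concern expressions linear in the curvature, and they need no bluntness. We do not use them.

Several ingredients below are adapted from other sources. Concave coordinates built from distance functions go back to Perelman \cite{perelman}. Testing a positive tensor against a solution of the Monge-Amp\`ere equation is the method of Serre's compensated integrability \cite{serre}. The form $\Theta_t$ of Section \ref{S:convergence} is that of Mathai and Quillen \cite{mq}. The subspaces $V(y)$ there are modeled on the decomposability bundle of Alberti and Marchese \cite{am}.

\section{Double forms and concave coordinates.}\label{S:prelim}
The main result of this section is Proposition \ref{P:coord}. Subsection \ref{Ss:double} is standard.

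\subsection{Double forms.}\label{Ss:double}
A double form of bidegree $(k,l)$ is a section of $\Lambda^kT^*M\otimes\Lambda^lT^*M$. The product is
$$(\alpha\otimes\beta)(\alpha'\otimes\beta')=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta').$$
Forms of bidegrees $(k,k)$ commute with each other. Symmetric 2-tensors have bidegree $(1,1)$. The curvature $R(Y,Z;Y',Z')=\langle R(Y,Z)Z',Y'\rangle$ has bidegree $(2,2)$, and $R=g^2/2$ on the unit sphere. The function $[\Theta]$ is the value of the $(n,n)$-component of $\Theta$ on $(e_1,\dots,e_n;e_1,\dots,e_n)$, where $e_l$ is an orthonormal basis.

Let $D=\sum_l(e^l\otimes1)\nabla_{e_l}$. Given a function $u$, let $\iota$ be the contraction with $\nabla u$ in the second factor. Then $D$ and $\iota$ are antiderivations with respect to the first and the second degree respectively. For compactly supported $\Theta$ one has $\int[D\Theta]=0$ by the Stokes formula, and $[\iota\Theta]=0$ for reasons of degree. The Bianchi and Ricci identities give
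\begin{equation}\label{E:bianchi}
Dg=0,\quad DR=0,\quad D\nabla^2u=-\iota R.
\end{equation}
Moreover $\iota g=du\otimes1$ and $\iota\nabla^2u=\frac12d|\nabla u|^2\otimes1$.

\subsection{Concave coordinates.}
Until the end of Section \ref{S:convergence} the point $p$ is blunt. Inequalities between vectors of $\RR^N$ are understood componentwise.

\begin{proposition}\label{P:coord}
There exist $N\in\mathbb N$, $\eps,r\in(0,1)$, and for large $i$ smooth maps $F_i=(f_1,\dots,f_N)\colon B(p_i,r)\to\RR^N$ with $F_i(p_i)=0$, such that
\newline
(1) $|\nabla f_a|\leq2$ and $H_a:=-\nabla^2f_a\geq g$ for all $a$;
\newline
(2) $\max_a df_a(Y)\geq\eps|Y|$ for every tangent vector $Y$;
\newline
(3) $F_i$ converge uniformly to a map $F\colon B(p,r)\to\RR^N$.
\end{proposition}

{\bf Proof.} \underline{Step 1.} Let $\xi_1,\xi_2,\dots$ be a dense sequence in $\Sigma_p$ consisting of directions of shortest paths. Given $N$, choose points $q_1,\dots,q_N\neq p$ on the first $N$ paths so close to $p$ that the comparison angles satisfy $\tilde\angle q_apq_b\geq\angle(\xi_a,\xi_b)-1/N$. Choose $q_{a,i}\in M_i$ converging to $q_a$.

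We claim that for some $N$ the following holds for all large $i$ and all $x$ in a ball of fixed radius about $p_i$. For every unit $Y\in T_xM_i$ there is $a$ such that $\langle\zeta,Y\rangle<-1/N$ for the initial direction $\zeta$ of every shortest path from $x$ to $q_{a,i}$.

Suppose not. Then for each $N$ there are counterexamples with $i$ arbitrarily large and $x$ arbitrarily close to $p_i$. By Toponogov's theorem we get unit vectors $Y,\zeta_1,\dots,\zeta_N\in\RR^n$ with
$$\langle\zeta_a,Y\rangle\geq-1/N,\qquad\angle(\zeta_a,\zeta_b)\geq\angle(\xi_a,\xi_b)-2/N.$$
A diagonal limit as $N\to\infty$ is a distance non-decreasing map from $\{\xi_a\}$ to a closed hemisphere. It extends to $\Sigma_p$ by choosing limit points. This contradicts bluntness.

\underline{Step 2.} Near $p_i$ the distance from $q_{a,i}$ has Hessian bounded above, in the barrier sense, by a constant independent of $i$. Smooth it by Riemannian convolution. As the radius of the convolution tends to 0, the function converges uniformly on compact sets, and its Lipschitz constant and upper Hessian bound are preserved up to $o(1)$; see \cite{gw}. The derivative of the convolution along $Y$ is an average of derivatives of the distance function along vectors close to $Y$. The strict inequality of Step 1 is an open condition on $(x,Y)$. So by compactness we obtain, on a ball of fixed radius, smooth functions $\tilde f_a$ converging as $i\to\infty$, with
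$$\tilde f_a(p_i)=0,\quad|\nabla\tilde f_a|\leq3/2,\quad\nabla^2\tilde f_a\leq\lambda g,\quad\max_ad\tilde f_a(Y)\geq2\eps|Y|.$$
Here $\lambda>0$ does not depend on $i$, and $\eps=1/(4N)$.

\underline{Step 3.} Put $\eta=\eps/(3N)$ and $f_a=\tilde f_a+\eta\sum_b(\tilde f_b-K\tilde f_b^2)$. On a ball where $2K|\tilde f_b|\leq1$ for all $b$, one has $|df_a-d\tilde f_a|\leq\eps$. Since $\sum_bd\tilde f_b^2\geq4\eps^2g$, on this ball
$$\nabla^2f_a\leq\big(\lambda(1+2N\eta)-8\eta K\eps^2\big)g.$$
It remains to take $K$ large and then $r$ small. \QED

\medskip
From now on $C$ and $c$ denote positive constants depending only on $n,N,\eps,r$. We often omit the index $i$. Let us record some consequences.

Put $G=\sum_adf_a^2$. Then $\eps^2g\leq G\leq4Ng$. By (2) the convex hull of the covectors $df_a$ at a point contains the $\eps$-ball. Applying this to a multiple of $-\sum df_a$, we find at each point a vector $\theta\in\RR^N$ with
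\begin{equation}\label{E:theta}
\sum_a\theta_adf_a=0,\qquad1\leq\theta_a\leq C_0:=1+2N/\eps.
\end{equation}

Let $\gamma\colon[0,1]\to B(p_i,r)$ be a shortest path joining $x,x'\in B(p_i,r/2)$. Concavity gives
\begin{equation}\label{E:concave}
dF_i(\dot\gamma(0))\geq F_i(x')-F_i(x)\geq dF_i(\dot\gamma(1)).
\end{equation}
Together with (2) this implies
\begin{equation}\label{E:bilip}
\max_a\big(f_a(x')-f_a(x)\big)\geq\eps\,d(x,x').
\end{equation}
The same inequality holds for $F$ on $X$. In particular $F$ is bi-Lipschitz on $B(p,r/2)$.

Let $\tau=\eps r/10$, and define subsets of $B(p_i,r/2)$ by
$$\Omega=\{f_a>-2\tau\mbox{ for all }a\},\qquad\Omega'=\{f_a\geq-\tau\mbox{ for all }a\}.$$
By (\ref{E:bilip}), $\Omega\subset B(p_i,r/5)$. By concavity, $\Omega$ contains every shortest path between two of its points. The set $\Omega'$ is compact and contains $B(p_i,\tau/2)$.

\section{Minimum points of convex functions.}\label{S:identity}
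The main result of this section is Proposition \ref{P:integral}.

\subsection{A family of convex functions.}
Let $\mathcal B\subset\RR^N$ be the closed ball of radius $R_0=2\sqrt N$ about the origin; it contains $F_i(\Omega)$. Call $U$ \emph{admissible} if it is a smooth convex function on a neighborhood of $\mathcal B$ whose gradient satisfies $|DU|\leq1$ on $\mathcal B$. Put
$$A_U=F_i^*(D^2U)+\sum_aH_a\geq g,$$
where $F_i^*(D^2U)=\sum U_{ab}\,df_a\otimes df_b$.

Fix a smooth convex non-increasing function $b$ on $(-2\tau,\infty)$ which vanishes on $[-\tau,\infty)$ and tends to $+\infty$ at $-2\tau$. For $t\in(2,\infty)^N$ consider on $\Omega$ the function
$$u_t=U\circ F_i+\sum_ab(f_a)-\sum_at_af_a.$$
Its Hessian $A_t$ satisfies
\begin{equation}\label{E:slack}
A_t\geq F_i^*(D^2U)+\sum_a(t_a-U_a)H_a\geq A_U.
\end{equation}
The function $u_t$ tends to $+\infty$ at $\pt\Omega$. Hence it has exactly one critical point $x(t)$, which depends smoothly on $t$. Write $\pt_a=\pt/\pt t_a$. Differentiating $du_t(x(t))=0$, we get
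\begin{equation}\label{E:dx}
A_t(\pt_ax,\cdot)=df_a.
\end{equation}

Fix a smooth function $\phi\geq0$ with compact support in $(2,\infty)^N$ which equals 1 on $[5/2,4C_0+2]^N$.

\begin{lemma}\label{L:coarea}
Let $\psi(x,A)\geq0$ be a continuous function of a point $x\in\Omega$ and a positive definite form $A$ on $T_xM_i$. Assume that $\psi(x,A)\det A$ is non-decreasing in $A$. Then
$$\int_{\Omega'}\psi(x,A_U)\det A_U\,d\vol\leq C\int\phi(t)\,\psi(x(t),A_t)\,dt.$$
\end{lemma}
{\bf Proof.} By (\ref{E:dx}) the map $t\mapsto x(t)$ is a submersion with Jacobian $\sqrt{\det G}/\det A_t\leq C/\det A_t$. The fiber over $x\in\Omega'$ consists of those $t\in(2,\infty)^N$ for which $\sum(t_a-U_a)df_a=0$ at $x$. By (\ref{E:theta}) it contains an $(N-n)$-dimensional ball of radius $1/2$ centered at $DU+4\theta$, and $\phi=1$ on this ball. Now apply the coarea formula and (\ref{E:slack}). \QED

\subsection{The identity.}
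For a positive definite form $A$ with an $A$-orthonormal basis $E_1,\dots,E_n$, and a double form $Q$ of bidegree $(2,2)$, put
$$S_A(Q)=\sum_{l,m}Q(E_l,E_m;E_l,E_m).$$
This does not depend on the basis. Define vector fields $W_a=G^{-1}df_a$. They satisfy
\begin{equation}\label{E:dual}
|W_a|\leq C,\qquad\sum_adf_a(Y)W_a=Y\quad\mbox{for all }Y.
\end{equation}
At the point $x(t)$ choose an $A_t$-orthonormal basis $E_l$, and put
$$\Gamma_{lm}=\sum_cH_c(E_l,E_m)W_c,\qquad\Gamma=\sum_l\Gamma_{ll}.$$
The vector $\Gamma$ does not depend on the basis, and neither does $\sum|\Gamma_{lm}|^2$.

\begin{lemma}\label{L:identity}
With all tensors evaluated at $x(t)$, one has
$$S_{A_t}(R)=-\sum_{a,b}\pt_a\pt_b\langle W_a,W_b\rangle+2\sum_a\pt_a\langle\Gamma,W_a\rangle+\sum_{l,m}|\Gamma_{lm}|^2-|\Gamma|^2.$$
\end{lemma}
{\bf Proof.} We sum over repeated indices. Let $\nabla_a$ be the covariant derivative along $\pt_ax$. By (\ref{E:dx}), $\pt_ax=df_a(E_l)E_l$. Differentiating (\ref{E:dual}) gives $df_a(Y)\nabla_ZW_a=H_c(Z,Y)W_c$, that is,
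$$df_a(E_m)\nabla_{E_l}W_a=\Gamma_{lm}=\Gamma_{ml}.$$
Consequently
$$\nabla_aW_a=\Gamma,\qquad\langle\nabla_aW_b,\nabla_bW_a\rangle=\sum_{l,m}|\Gamma_{lm}|^2.$$
Also by (\ref{E:dual}),
$$\langle R(\pt_ax,\pt_bx)W_a,W_b\rangle=\langle R(E_l,E_m)E_l,E_m\rangle=-S_{A_t}(R).$$
Since $\nabla_a\nabla_bW_a=\nabla_b\Gamma+R(\pt_ax,\pt_bx)W_a$, we obtain
\begin{align*}
\pt_a\pt_b\langle W_a,W_b\rangle
&=\langle\nabla_a\nabla_bW_a,W_b\rangle+\langle\nabla_bW_a,\nabla_aW_b\rangle+|\Gamma|^2+\langle W_a,\nabla_a\Gamma\rangle\\
&=-S_{A_t}(R)+2\langle\nabla_a\Gamma,W_a\rangle+\sum_{l,m}|\Gamma_{lm}|^2+|\Gamma|^2.
\end{align*}
Finally $\langle\nabla_a\Gamma,W_a\rangle=\pt_a\langle\Gamma,W_a\rangle-|\Gamma|^2$. \QED

\medskip
Put $\tilde R=R+g^2$. Its sectional curvatures are $\sec+2\geq1$.

\begin{proposition}\label{P:integral}
For every admissible $U$,
$$\int_{\Omega'}\big(1+S_{A_U}(\tilde R)\big)\det A_U\,d\vol\leq C.$$
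\end{proposition}
{\bf Proof.} By (\ref{E:slack}), $0\leq H_c\leq A_t$. Hence $|H_c(E_l,E_m)|\leq1$ and $|\Gamma_{lm}|\leq C$. Multiply the identity of Lemma \ref{L:identity} by $\phi$ and move all derivatives onto $\phi$. This gives $\int\phi\,S_{A_t}(R)\,dt\leq C$. Since $A_t\geq g$, also $S_{A_t}(g^2)\leq2n^2$. Therefore $\int\phi\,(1+S_{A_t}(\tilde R))\,dt\leq C$.

To apply Lemma \ref{L:coarea}, let $0<A\leq A'$, and diagonalize both forms in one basis. In this basis $S_A(\tilde R)\det A$ is a linear combination of products of $n-2$ diagonal entries of $A$. Its coefficients are positive multiples of sectional curvatures of $\tilde R$ and do not depend on $A$. So it does not decrease when $A$ is replaced by $A'$. \QED

\section{Domination of the curvature.}\label{S:domination}
In this section we prove Proposition \ref{P:dom} and deduce Theorem \ref{T:bound}.

\subsection{The Monge-Amp\`ere equation.}
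We use two classical facts about a Euclidean ball $B\subset\RR^n$ of radius $s$. If $\varrho$ is smooth and positive on $\bar B$, then the problem $\det D^2v=\varrho$, $v|_{\pt B}=0$ has a smooth convex solution \cite{cns}. By Alexandrov's maximum principle \cite[Theorem 1.4.2]{gutierrez}, $|v|\leq C(n)\,s\,(\int_B\varrho)^{1/n}$. Hence, by convexity, $|Dv|\leq C(n)(\int_B\varrho)^{1/n}$ on the concentric ball of radius $s/2$.

\begin{lemma}\label{L:MA}
Let $K\subset\Omega'$ be compact, and let $\mu\geq0$ be a continuous function on $K$ with $\int_K\mu\,d\vol\leq1$. There is an admissible $U$ with $\det A_U\geq c\mu$ on $K$.
\end{lemma}
{\bf Proof.} For an $n$-element set $I\subset\{1,\dots,N\}$, let $f^I=(f_a)_{a\in I}$, and let $J_I\leq 2^n$ be the absolute value of the Jacobian of $f^I$. By the Cauchy-Binet formula, $\sum_IJ_I^2=\det G\geq\eps^{2n}$. So for a suitable $c_1>0$ the compact sets $K_I=\{x\in K\mid J_I(x)\geq c_1\}$ cover $K$.

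For $z\in\RR^n$ let $\mu_I(z)$ be the maximum of $\mu$ on $K_I\cap(f^I)^{-1}(z)$, or 0 if this set is empty. The function $\mu_I$ is bounded and upper semicontinuous. By the area formula, $\int\mu_I\leq2^n$. On the closed ball of radius $2R_0$ choose a smooth positive function $\varrho_I\geq\mu_I$ with integral at most $2^n+1$. Let $v_I$ solve the Dirichlet problem above with right hand side $\varrho_I$.

Put $U(y)=c_2\sum_Iv_I((y_a)_{a\in I})$. For small $c_2$ this function is admissible. On $K_I$ we have
$$\det A_U\geq c_2^n\,J_I^2\cdot\varrho_I\circ f^I\geq c_2^nc_1^2\,\mu.$$
\QED

\subsection{Proof of Theorem \ref{T:bound}.}
\begin{proposition}\label{P:dom}
For every $\eta>0$ there are an admissible $U$ and a Borel set $E\subset\Omega'$ with $\vol(E)<\eta$ such that on $\Omega'\setminus E$
$$\sec(\sigma)+2\leq C\det(A_U|_\sigma)\quad\mbox{for all 2-planes }\sigma.$$
At these points all components of $R$ in any $A_U$-orthonormal basis are bounded by $C$.
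\end{proposition}
{\bf Proof.} Define a positive continuous function on $\Omega'$ by
$$\Phi_U(x)=\min_{\sigma\subset T_xM_i}\left(\frac{\det(A_U|_\sigma)}{\sec(\sigma)+2}\right)^{1/2}.$$
It is concave in $U$, because $\sqrt{\det}$ is concave on positive $2\times2$ matrices. Computing $S_{A_U}(\tilde R)$ in a basis whose first two vectors span $\sigma$, we see that $\Phi_U^{-2}\leq S_{A_U}(\tilde R)$.

\underline{Step 1.} Let $\mu\in L^\infty(\Omega')$ be a probability density. By Lusin's theorem there is a compact set $K$ on which $\mu$ is continuous and such that $\int_K\mu\geq1/2$. Take $U$ from Lemma \ref{L:MA}. By Proposition \ref{P:integral}, $\int_K\Phi_U^{-2}\mu\leq C$. H\"older's inequality gives
$$\frac12\leq\Big(\int_K\Phi_U\,\mu\Big)^{2/3}\Big(\int_K\Phi_U^{-2}\mu\Big)^{1/3}.$$
Hence $\int\Phi_U\,\mu\geq c_0$, where $c_0>0$ depends only on $n,N,\eps,r$.

\underline{Step 2.} Let $\mathcal C\subset L^1(\Omega')$ consist of the functions bounded above by $\Phi_U$ for some admissible $U$. This set is convex. Suppose that the constant function $c_0$ is not in its closure. The Hahn-Banach theorem gives a non-zero $\mu\in L^\infty$ with
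$$\sup_{\psi\in\mathcal C}\int\psi\mu<c_0\int\mu.$$
Subtracting a non-negative function does not lead out of $\mathcal C$, so $\mu\geq0$. After normalization this contradicts Step 1.

Thus $\int(c_0-\Phi_U)_+$ can be made arbitrarily small. Take $E=\{\Phi_U<c_0/2\}$. The last assertion follows from $|\sec|\leq\sec+2$, since the components of a curvature tensor are obtained from its sectional values by polarization. \QED

\medskip
{\bf Proof of Theorem \ref{T:bound}.} Take $\rho=\tau/2$ and $w=U\circ F_i-2\sum_af_a$. Then $A_U\leq\nabla^2w\leq3A_U$. So part (1) follows from Propositions \ref{P:integral} and \ref{P:dom}.

At a point of $\Omega'\setminus E$ choose an orthonormal basis $e_l$ which diagonalizes $A_U$, with eigenvalues $s_l^{-2}\geq1$. The components of $R^j$ in the basis $s_le_l$ are bounded by $C$. Passing to the basis $e_l$ multiplies each of them by at most $\prod s_l^{-2}=\det A_U$. Therefore
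\begin{equation}\label{E:L1}
\int_{\Omega'}|R^j|\leq C\int_{\Omega'}\det A_U+\eta\max_{\Omega'}|R^j|.
\end{equation}
Apply Proposition \ref{P:integral} and let $\eta\to0$ with $i$ fixed. \QED

\section{Convergence of the curvature measures.}\label{S:convergence}
In this section we prove Theorem \ref{T:conv}. The measures $\Lambda_k$ are included in a family depending on a parameter $t\in\RR^N$, which now ranges over the whole space. Put
$$O=\{y\in\RR^N\mid y_a>-\tau\mbox{ for all }a\}.$$

\subsection{Two integral identities.}
Let $u=\sum t_af_a$ and
$$\Theta_t=\exp\big(R+\nabla^2u-\tfrac12|\nabla u|^2\big).$$
For a multi-index $I=(a_1,\dots,a_k)$ put $df_I=df_{a_1}\wedge\dots\wedge df_{a_k}$ and $aI=(a,a_1,\dots,a_k)$. For $|I|=|J|$ define functions on $\Omega'$ by
$$\vartheta_{I,J}(t)=[(df_I\otimes df_J)\,\Theta_t],\qquad\vartheta^g_{I,J}(t)=[g\,(df_I\otimes df_J)\,\Theta_t].$$
Note that $\vartheta_{I,J}=\vartheta_{J,I}$. If $J=(b_0,b_1,\dots)$, we write $J_q$ for $J$ with $b_q$ omitted.

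\begin{lemma}\label{L:stokes}
Let $\chi\in C_c^\infty(O)$. Regard $\chi$ and its partial derivatives $\chi_a$ as functions on $\Omega'$ by composing them with $F_i$. If $|I|=k$ and $|J|=k+1$, then
\begin{equation}\label{E:I}
\int\chi\sum_q(-1)^q\pt_{b_q}\vartheta_{I,J_q}=-\int\sum_a\chi_a\vartheta_{aI,J}.
\end{equation}
If $|I|=k-1$ and $|J|=k$, then
\begin{equation}\label{E:II}
\int\chi\Big(\sum_q(-1)^q\pt_{b_q}\vartheta^g_{I,J_q}+\sum_at_a\vartheta_{aI,J}\Big)=-\int\sum_a\chi_a\vartheta^g_{aI,J}.
\end{equation}
\end{lemma}
{\bf Proof.} By the formulas of Subsection \ref{Ss:double}, the operator $D+\iota$ annihilates the exponent in $\Theta_t$, and hence annihilates $\Theta_t$. Moreover $(D+\iota)g=du\otimes1$. For $\beta$ of bidegree $(m,m+1)$ and any $\Theta$,
$$(D-\iota)(\beta\Theta)=\big((D-\iota)\beta\big)\Theta+(-1)^m\beta\,(D+\iota)\Theta.$$
Take $\beta=\chi\,df_I\otimes df_J$. Then
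$$(D-\iota)\beta=(d\chi\wedge df_I)\otimes df_J+\chi\sum_q(-1)^q\big(\nabla^2f_{b_q}-\langle\nabla u,\nabla f_{b_q}\rangle\big)(df_I\otimes df_{J_q}).$$
Also $\pt_b\Theta_t=(\nabla^2f_b-\langle\nabla u,\nabla f_b\rangle)\Theta_t$. Now $\int[(D-\iota)(\beta\Theta)]=0$ with $\Theta=\Theta_t$ is (\ref{E:I}). With $\Theta=g\Theta_t$ it is (\ref{E:II}), because $(-1)^m\beta\,(du\otimes1)=\chi\,(du\wedge df_I)\otimes df_J$. \QED

\subsection{Passing to the limit.}
For each $i$ take $U$ and $E$ from Proposition \ref{P:dom} with $\eta=\eta_i$ so small that
$$\eta_i\max_{\Omega'}\Big(1+|R|+\sum_a|H_a|\Big)^n\to0.$$
Then $E$ does not contribute to the limits of the integrals in Lemma \ref{L:stokes}.

At $x\in\Omega'\setminus E$ choose, measurably in $x$, an orthonormal basis $e_l$ diagonalizing $A_U$, with eigenvalues $s_l^{-2}$. Let $\omega(x)$ be the collection of the following data:
\newline
(a) the point $y=F_i(x)$;
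\newline
(b) the vectors $v_l=dF_i(e_l)\in\RR^N$ and the numbers $s_l\in(0,1]$;
\newline
(c) the components of $R$ and of all $H_a$ in the basis $s_le_l$.

These data lie in a compact set $\mathcal Q$ independent of $i$. Let $\Xi_i$ be the push-forward of $\det A_U\,d\vol$ from $\Omega'\setminus E$ to $\mathcal Q$. The masses of $\Xi_i$ are bounded by Proposition \ref{P:integral}. In the basis $s_le_l$ the form $g$ has components $s_l^2\delta_{lm}$, and $df_a$ has components $s_lv_l^a$. Hence
$$\vartheta_{I,J}(t)=z_{I,J}(\omega(x),t)\det A_U,$$
where $z_{I,J}$ is a function independent of $i$ of the form
\begin{equation}\label{E:gauss}
z_{I,J}(\omega,t)=e^{-\frac12\sum_l(t\cdot v_l)^2}\times(\mbox{a polynomial in }\omega\mbox{ and }t).
\end{equation}
The same holds with any number of additional factors $g$.

We also need symmetric non-negative matrix-valued measures $T_i$ on $\RR^N$. In the notation of Section \ref{S:identity}, with the same $U$, they are defined by
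$$\int\chi\,dT_i^{ab}=\int\phi(t)\,\chi\big(F_i(x(t))\big)\,A_t^{-1}(df_a,df_b)\,dt.$$
Their masses are bounded, as $A_t\geq g$. By (\ref{E:dx}) and the chain rule,
\begin{equation}\label{E:div}
\Big|\sum_b\int\chi_b\,dT_i^{ab}\Big|=\Big|\int\phi\;\pt_a\big(\chi(F_i(x(t)))\big)\,dt\Big|\leq C\sup|\chi|.
\end{equation}
For a covector $\xi$ the function $A^{-1}(\xi,\xi)\det A=|\xi|^2\det(A|_{\ker\xi})$ is non-decreasing in $A$. So Lemma \ref{L:coarea} gives, for $\chi\geq0$,
\begin{equation}\label{E:lower}
\int\chi\,dT_i\geq c\int\chi(y)\sum_ls_l^2\,v_l\otimes v_l\,d\Xi_i.
\end{equation}

Consider any two subsequences of $\{M_i\}$. After refining them, $(\Xi_i,T_i)$ converges weakly to $(\Xi',T')$ along the first and to $(\Xi'',T'')$ along the second. Put $T=T'+T''$. By (\ref{E:div}) the divergence of $T$ is a finite measure.

Let $\nu$ be the sum of $\operatorname{tr}T$, $|\operatorname{div}T|$, and the $y$-marginals of $\Xi'$ and $\Xi''$, all restricted to $O$. It is supported on $F(\bar B(p,r/5))$. Over $O$ write
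$$T=\mathcal T(y)\,\nu,\qquad\Xi'=\int\Xi'_y\,d\nu(y),\qquad\Xi''=\int\Xi''_y\,d\nu(y).$$
Let $\mathcal Q_y$ be the compact set of points of $\operatorname{supp}(\Xi'+\Xi'')$ lying over $y$. For $\nu$-almost every $y$ it carries $\Xi'_y$ and $\Xi_y''$. Let $V(y)\subset\RR^N$ be the image of the matrix $\mathcal T(y)$. By (\ref{E:lower}), for $\nu$-almost every $y$,
\begin{equation}\label{E:inV}
s_lv_l\in V(y)\quad\mbox{for all }l\mbox{ and for }(\Xi'_y+\Xi''_y)\mbox{-almost every }\omega.
\end{equation}

\subsection{The subspaces $V(y)$.}
For $\omega\in\mathcal Q_y$ let $L_\omega\colon\RR^n\to\RR^N$ send the standard basis to $v_1,\dots,v_n$. By Proposition \ref{P:coord}(2),
\begin{equation}\label{E:span}
\max_a(L_\omega Y)_a\geq\eps|Y|\quad\mbox{for all }Y\in\RR^n.
\end{equation}
In particular $L_\omega$ is injective.

\begin{proposition}\label{P:V}
For $\nu$-almost every $y$ the following holds, where $V=V(y)$.
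\newline
(1) $V\subset L_\omega(\RR^n)$ for all $\omega\in\mathcal Q_y$, and the Euclidean norm $|v|_y:=|L_\omega^{-1}v|$ on $V$ does not depend on $\omega\in\mathcal Q_y$.
\newline
(2) If $\dim V<n$, there is $t^0\in V^\perp$ such that $L_\omega^*t^0\neq0$ for all $\omega\in\mathcal Q_y$.
\end{proposition}
{\bf Proof.} \underline{Step 1.} By the differentiation theorem for Radon measures \cite[Chapter 2]{mattila}, $\nu$-almost every $y$ is a Lebesgue point of $\mathcal T$ at which
$$m(s):=s^{-N-1}\nu(B(y,s))\to\infty\quad\mbox{as }s\to0.$$
Fix such a point. Choose $r_h\in(0,1/h]$ with $m(r_h)\leq2\inf_{(0,1/h]}m$. Rescale $\nu$ from $B(y,r_h)$ to the open unit ball and normalize its mass to be 1. After passing to a subsequence these measures converge to a measure $\nu_0$ on the open unit ball. By the choice of $r_h$ one has $\nu_0(\bar B(0,s))\geq s^{N+1}/2$ for $s<1$. So $0\in\operatorname{supp}\nu_0$.

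Under the same rescaling $T$ converges to $\mathcal T(y)\nu_0$. Its divergence acquires an extra factor $r_h$, and $|\operatorname{div}T|\leq\nu$. Hence $\operatorname{div}(\mathcal T(y)\nu_0)=0$. This means that the derivatives of $\nu_0$ along $V$ vanish. Thus $\operatorname{supp}\nu_0$ contains all $v\in V$ with $|v|<1$, and
\begin{equation}\label{E:tangent}
\dist\big(y+r_hv,\,F(\bar B(p,r/5))\big)=o(r_h).
\end{equation}
By compactness this is uniform in $v\in V$ with $|v|\leq1/2$.

\underline{Step 2.} Write $y=F(x)$. Every $\omega\in\mathcal Q_y$ is a limit of $\omega(x_i)$ along a subsequence, where $x_i\to x$ because $F$ is injective. Let $x'\in B(p,r/2)$. Join $x_i$ by shortest paths to points converging to $x'$, and pass to the limit in (\ref{E:concave}). We obtain $Y\in\RR^n$ with
\begin{equation}\label{E:Y}
|Y|=d(x,x'),\qquad L_\omega Y\geq F(x')-y.
\end{equation}

Let $v\in V$, $|v|<1$. By (\ref{E:tangent}) there are points $x_h^\pm$, independent of $\omega$, with $F(x_h^\pm)=y\pm r_hv+o(r_h)$. By (\ref{E:bilip}), $d(x,x_h^\pm)=O(r_h)$. Let $Y_h^\pm$ be the corresponding vectors from (\ref{E:Y}), divided by $r_h$. Any limit point $(Y^+,Y^-)$ satisfies $L_\omega Y^\pm\geq\pm v$. So $L_\omega(Y^++Y^-)\geq0$, and (\ref{E:span}) applied to $-(Y^++Y^-)$ forces $Y^++Y^-=0$. Hence $L_\omega Y^+=v$, and
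$$|L_\omega^{-1}v|=\lim_{h\to\infty}d(x,x_h^+)/r_h.$$
This proves (1).

\underline{Step 3.} Let $\dim V<n$. We claim that for some $x'\in B(p,r/2)$ there is no $v\in V$ with $F(x')-y\leq v$.

Suppose the contrary. Let $x'\in B(x,cr_h)$, and choose $v\in V$ with $F(x')-y\leq v$. By part (1) and (\ref{E:span}) applied to $-L_\omega^{-1}v$, we have $|v|\leq C|F(x')-y|$. This is at most $r_h/2$ if $c$ is small. By (\ref{E:tangent}) there is $x''$ with $F(x'')=y+v+o(r_h)$. Then $F(x')-F(x'')\leq o(r_h)$, so $d(x',x'')=o(r_h)$ by (\ref{E:bilip}). Therefore $F(B(x,cr_h))$ lies within $o(r_h)$ of $y+V$.

Since $F$ is bi-Lipschitz, for any fixed $\eta>0$ and large $h$ the ball $B(x,cr_h)$ is covered by $C\eta^{1-n}$ balls of radius $\eta r_h$. Its $\ch^n$-measure is then $o(r_h^n)$. This contradicts the Bishop-Gromov inequality in $X$, and the claim follows.

Separate $F(x')-y$ from the closed convex cone $V-[0,\infty)^N$. We get $t^0\geq0$ with $t^0\in V^\perp$ and $t^0\cdot(F(x')-y)>0$. For any $\omega\in\mathcal Q_y$ the vector $Y$ of (\ref{E:Y}) satisfies $t^0\cdot L_\omega Y>0$. This proves (2). \QED

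\subsection{Proof of Theorem \ref{T:conv}.}
Put
$$\delta_{I,J}(y,t)=\int z_{I,J}(\omega,t)\,d(\Xi'_y-\Xi''_y)(\omega).$$
This is a smooth function of $t$, symmetric in $I,J$. Let $\sum P^{ab}(y)v^av^b$ be a quadratic form on $\RR^N$ which restricts to $|v|_y^2$ on $V(y)$. By (\ref{E:inV}) and Proposition \ref{P:V}(1), for almost every $\omega$,
$$\sum_{a,b}P^{ab}(y)\,(s_lv_l^a)(s_mv_m^b)=s_l^2\delta_{lm}.$$
In other words, in the limit one may substitute
\begin{equation}\label{E:subst}
g=\sum_{a,b}P^{ab}(y)\,df_a\otimes df_b,
\end{equation}
with the same coefficients for both subsequences.

\begin{lemma}\label{L:zero}
For $\nu$-almost every $y$ one has $\delta_{I,J}(y,t)=0$ for all $I,J,t$.
\end{lemma}
{\bf Proof.} We use descending induction on $k=|I|=|J|$. For $k>n$ there is nothing to prove. Assume the statement for $k+1$.

Pass to the limit in Lemma \ref{L:stokes} along both subsequences and subtract. The right hand sides cancel, by the induction assumption and (\ref{E:subst}). Since $\chi$ is arbitrary, we get the following for $\nu$-almost every $y$, first for rational $t$ and then for all $t$:
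\begin{gather}
\sum_q(-1)^q\pt_{b_q}\delta_{I,J_q}=0\qquad(|I|=k,\ |J|=k+1),\label{E:closed}\\
\sum_{q,a,b}(-1)^qP^{ab}\pt_{b_q}\delta_{aI,bJ_q}+\sum_at_a\delta_{aI,J}=0\qquad(|I|=k-1,\ |J|=k).\label{E:second}
\end{gather}
Apply (\ref{E:closed}) to the pair $aI,bJ$. It turns (\ref{E:second}) into
\begin{equation}\label{E:coclosed}
\sum_{a,b}P^{ab}\pt_b\delta_{aI,J}+\sum_at_a\delta_{aI,J}=0.
\end{equation}

Fix such a point $y$ and a multi-index $J$ of length $k$. Consider the $k$-form $\alpha=\sum_I\delta_{I,J}\,dt_I$ on the space of parameters $t$, the sum being over increasing multi-indices. By (\ref{E:closed}) and symmetry, $\alpha$ is closed. By (\ref{E:inV}), its contraction with any vector of $V^\perp$ vanishes. Cartan's formula shows that $\alpha$ is invariant under translations along $V^\perp$.

\underline{Case 1.} Let $\dim V<n$. Take $t^0$ from Proposition \ref{P:V}(2). By compactness $|L_\omega^*t^0|$ is bounded away from 0 on $\mathcal Q_y$. By (\ref{E:gauss}), the coefficients of $\alpha$ at $t+\lambda t^0$ tend to 0 as $\lambda\to\infty$. They do not depend on $\lambda$, so $\alpha=0$.

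\underline{Case 2.} Let $\dim V=n$. Then for every $\omega\in\mathcal Q_y$ the vectors $v_l$ form a basis of $V$ orthonormal for $|\cdot|_y$. Make a linear change of coordinates in $\RR^N$, and the dual change of $t$, so that the first $n$ coordinate vectors form such a basis. Then $\alpha$ is a form in $t=(t_1,\dots,t_n)$ only, and by (\ref{E:gauss}) its coefficients are polynomials multiplied by $e^{-|t|^2/2}$.

\underline{Subcase 2a.} Let $k=n$. Then $z_{I,J}(\omega,t)$ equals $\prod_ls_l^2$ times a function of $y$ and $t$. As $\prod s_l^2\cdot\det A_U=1$, the $y$-marginals of $\prod s_l^2\cdot\Xi'$ and $\prod s_l^2\cdot\Xi''$ are limits of $(F_i)_*\vol$. Without collapse the volume measures converge weakly to $\ch^n$ \cite[Theorem 10.8]{bgp}. So these marginals coincide on $O$, and $\alpha=0$ for almost every $y$ of this case.

\underline{Subcase 2b.} Let $k<n$. For $k\geq1$, equation (\ref{E:coclosed}) reads
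$$\sum_{a=1}^n(\pt_a+t_a)\,\iota_a\alpha=0,$$
where $\iota_a$ is the contraction with $\pt_a$. For $k=0$ this holds trivially. Apply $d$, and use $d\alpha=0$ and Cartan's formula. Each coefficient $f$ of $\alpha$ then satisfies
$$\Delta f+\sum_at_a\pt_af+kf=0.$$
Writing $f=e^{-|t|^2/2}Q$ with a polynomial $Q$, we obtain
$$\Delta Q-\sum_at_a\pt_aQ=(n-k)Q.$$
If $Q\neq0$, comparison of the top degree terms gives $-\deg Q=n-k>0$, which is impossible. Hence $\alpha=0$. \QED

\medskip
{\bf Proof of Theorem \ref{T:conv}.} For $k+2j=n$ one has $[R^jg^k]=j!\,[g^k\Theta_0]$. By (\ref{E:subst}), the difference of the limits of $(F_i)_*\Lambda_k$ along our two subsequences has a density with respect to $\nu$ which is a linear combination of the numbers $\delta_{I,J}(y,0)$. It vanishes by Lemma \ref{L:zero}. The two subsequences were arbitrary, and the total variations are bounded by (\ref{E:L1}). So $(F_i)_*\Lambda_k$ converges weakly on $O$.

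The map $F$ is a homeomorphism of $B(p,r/2)$ onto its image, it maps $B(p,\tau/2)$ into $O$, and $F\circ\pi_i-F_i\to0$ uniformly. Hence $(\pi_i)_*\Lambda_k$ converges weakly on $B(p,\tau/2)$.

If a second sequence with a common lower curvature bound converges to $X$ without collapse, apply this result to the sequence which alternates between the two, after a common rescaling. This shows that the limit near $p$ is the same. \QED

\section{Global consequences.}\label{S:corollaries}
{\bf Proof of Corollary \ref{C:B}.} For large $i$ the manifolds $M_i$ are closed. Cover $X$ by finitely many neighborhoods from Theorem \ref{T:conv}, and use a partition of unity. It follows that $V_k(M_i)=((\pi_i)_*\Lambda_k)(X)$ converges and that the limit does not depend on the sequence. If $X$ is a Riemannian manifold, compare with the constant sequence. \QED

\medskip
{\bf Proof of Corollary \ref{C:A}.} After rescaling, $\rho=1$ and $\kappa\leq1$. Let $\tilde M$ be the universal cover. We claim that there are $r_0\in(0,1)$ and $C_1$, depending only on $n$ and $\delta$, such that
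$$\int_{B(\tilde x,r_0)}|R^j|\leq C_1\quad\mbox{for all }\tilde x\in\tilde M.$$

Otherwise there is a sequence of pointed covers $(\tilde M_i,p_i)$ satisfying the hypothesis, with $\int_{B(p_i,1/i)}|R^j|\geq i$. By Gromov's compactness theorem a subsequence converges to some $(X,p)$, and the volume bound excludes collapse. By the Bishop-Gromov inequality, $\vol B(p_i,s)\geq(\frac12+\delta)v_0(s)$ for all $s\leq1$. By volume convergence the density of $X$ at $p$ is at least $\frac12+\delta$. So $p$ is blunt, contrary to Theorem \ref{T:bound}(2). The claim follows.

Consider the set of pairs of points of $\tilde M$ at distance less than $r_0$, modulo the diagonal action of the deck group. Integrate over it the value of $|R^j|$ at the first point, in the two possible orders. This gives
$$\int_M|R^j|(x)\,\vol B(\tilde x,r_0)\,dx=\int_M\Big(\int_{B(\tilde x,r_0)}|R^j|\Big)dx\leq C_1\vol(M),$$
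where $\tilde x$ is any lift of $x$. Since $\vol B(\tilde x,r_0)\geq\frac12v_0(r_0)$, the corollary follows. \QED

\end{document}
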